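\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\res}{{\downarrow}}
\newcommand{\tr}{{\mathsf T}}
\newcommand{\nor}{\trianglelefteq}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Aut}{Aut}
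\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title{Isomorphism Testing Parameterized by an Excluded Vertex-Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
 We show that isomorphism of graphs that exclude some $h$-vertex graph as a vertex-minor can be decided in time $f(h)n^{\CO(1)}$ for a computable function $f$.
 So one exponent suffices for all proper vertex-minor-closed classes, and isomorphism is fixed-parameter tractable in the rank-width.
 The same algorithm handles graphs that exclude a biclique as a subgraph and some graph as an induced minor.
 In particular, it is an fpt test for $K_h$-minor-free graphs with computable dependence on $h$, which answers a question of Neuen.

 The proof uses no structure theorem for minors or vertex-minors.
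 It rests on a spectral dichotomy for graphs that are stable under the Weisfeiler-Leman algorithm, and on an fpt algorithm that compares multisets of cosets under groups whose non-abelian composition factors have bounded order.
\end{abstract}

\section{Introduction}

No polynomial-time algorithm is known for the Graph Isomorphism Problem.
Babai \cite{Babai16} proved a quasipolynomial upper bound, which has recently been lowered to $n^{\CO(\log n)}$ \cite{HJ26a} and then to $n^{o(\log n)}$ \cite{HJ26b,Common26}.
Many restricted classes admit polynomial-time tests, but the exponent typically grows with the parameter that defines the class.
This paper is about removing that dependence, i.e., about \emph{fpt} algorithms, which run in time $f(h)n^{\CO(1)}$ for a parameter $h$.

For sparse graphs, fpt tests are known for tree-width \cite{LPPS17}, for Euler genus \cite{Kawarabayashi15,Neuen21} and, by very recent work of Ye, Chu and Lin \cite{YCL26}, for maximum degree.
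Lokshtanov, Pilipczuk, Pilipczuk and Saurabh \cite{LPPS22} achieve time $f(h)n^{\CO(1)}$ on $K_h$-minor-free graphs, but without a computable bound on $f$.
Neuen \cite{Neuen21} obtains an explicit bound for $K_{3,h}$-minor-free graphs and asks for a computable one in general.

Dense graphs are less well understood.
Here the role of minors is played by \emph{vertex-minors}, the role of tree-width by rank-width, and the role of planar graphs by circle graphs \cite{Oum05,GKMW23}.
Isomorphism can be tested in polynomial time for circle graphs \cite{KKZ22}, and in time $n^{\CO(k)}$ for rank-width $k$ \cite{GS15,GN23}.
For an arbitrary excluded vertex-minor I know of no published polynomial-time test, even with an exponent depending on the excluded graph.
Our main result gives such a test with an absolute exponent.

\begin{theorem}\label{thm:main}
 There is a computable function $f$ such that isomorphism of $n$-vertex graphs that exclude some $h$-vertex graph as a vertex-minor can be decided deterministically in time $f(h)n^{\CO(1)}$.
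\end{theorem}

It follows that isomorphism is fixed-parameter tractable in the rank-width, one of the open cases named in \cite{Neuen21}.
The algorithm also settles the question about minors, in a more general form.

\begin{theorem}\label{thm:sparse}
 The same bound holds for graphs that exclude $K_{h,h}$ as a subgraph and some $h$-vertex graph as an induced minor.
 In particular, it holds for $K_h$-minor-free graphs.
\end{theorem}

Our starting point is the treatment of $(t,k)$-WL-bounded graphs in \cite{Neuen21}.
There, one alternates between running the Weisfeiler-Leman algorithm and splitting small color classes, and a permutation group on the colors accounts for the choices made.
We allow a color class of any size to be split, provided it carries an eigenspace of small dimension.
This step is taken from Neuen's test for $F$-free tournaments \cite{Neuen26}, which builds on work of Evdokimov and Ponomarenko \cite{EP97}.
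Our structural result says that nothing else is needed.
Once no class can be split, we complement all dense pairs of classes.
Either the resulting graph is disconnected and we recurse, or random shortest paths exhibit every $h$-vertex graph as a vertex-minor.

The groups that arise contain rotation groups of long cycles.
So their abelian composition factors are unbounded, unlike those in Luks's algorithm for bounded degree \cite{Luks82}.
Moreover, combining the components requires us to compare multisets of cosets.
We therefore prove an fpt algorithm for this task, parameterized by the order of the largest non-abelian composition factor (Theorem~\ref{thm:multisets}).
It implies fixed-parameter tractability in the maximum degree, a result that is due to \cite{YCL26}.
I know that paper only through the statement quoted in \cite{HJ26b}, and its methods may overlap with ours.
Our proof draws on Luks's use of Clifford theory for matrix groups \cite{Luks92}, on the analysis of primitive groups in \cite{GSS98,GNS23}, and on the handling of hypergraphs and sets of cosets in \cite{Miller83,SW19}.
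Through the results we cite, it depends on the classification of finite simple groups.

\medskip

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:groups} contains the group-theoretic algorithm.
Section~\ref{sec:overview} states the structural dichotomy, which is proved in Section~\ref{sec:paths}.
The isomorphism test is put together in Section~\ref{sec:algorithm}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs}

Graphs are finite, simple and undirected, and logarithms are binary.
Two vertex sets \emph{touch} if they intersect or are joined by an edge.
An \emph{induced minor} is obtained by deleting vertices and contracting edges.
\emph{Local complementation} at $v$ complements the subgraph induced by the neighbors of $v$.
A \emph{vertex-minor} is obtained by local complementations and vertex deletions.
Let $a_v$ be the column of $v$ in the adjacency matrix over $\FF_2$.
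Complementing at $v$ adds $a_va_v^\tr$ to the off-diagonal entries.
To \emph{pivot away} an edge $uv$ is to complement at $u,v,u$ and then delete $u$ and $v$.
On the remaining vertices this adds $a_ua_v^\tr + a_va_u^\tr$.

\subsection{Weisfeiler-Leman Algorithm}

We only use the $2$-dimensional algorithm.
Initially, a pair $(v,w)$ is colored by the colors of $v$ and $w$ and by whether they are equal or adjacent.
One round extends the color $\chi(v,w)$ by the function that maps $(c,c')$ to the number of $u$ with $\chi(v,u) = c$ and $\chi(u,w) = c'$.
After $n^2$ rounds the partition no longer changes.
The real matrices that are constant on its classes then form the \emph{coherent algebra} (see \cite{ChenP19}).
It contains the adjacency matrix and is closed under products, transposition and entrywise functions.

A vertex-colored graph is \emph{stable} if the algorithm splits none of its vertex color classes.
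Recoloring every $v$ by the final color of $(v,v)$ makes a graph stable.
In a stable graph, every matrix of the coherent algebra has constant diagonal on each color class $Y$, and constant row sums and column sums on each block $Y \times Y'$.

\subsection{Group Theory}

Groups are finite and act on the right; see \cite{DixonM96,Isaacs08} for background.
Let $\CG_s$ be the class of groups whose non-abelian composition factors have order at most $s$.
It is closed under subgroups, quotients and extensions.
A number is \emph{bounded} if it is at most a computable function of $s$.
It is \emph{small} if it is at most a bounded multiple of a fixed polynomial in the input size, and an algorithm is \emph{efficient} if its running time is small.
Besides Clifford's theorem and the solvability of outer automorphism groups of simple groups, we use the following facts.
\begin{enumerate}[label=(F\arabic*)]
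 \item\label{f:bcp} For some bounded $c$, every $\CG_s$-group of degree $b$ has order at most $c^b$, and at most $b^c$ if it is primitive \cite{BCP82}.
 \item\label{f:pyber} A primitive group of degree $b$ has at most $\log b$ non-abelian composition factors \cite[Theorem 2.10]{Pyber93}.
 \item\label{f:wielandt} (Wielandt) A minimal normal subgroup normalizes every subnormal subgroup.
 \item\label{f:scott} (Scott) A proper subgroup of a direct product of non-abelian simple groups has a proper projection to one factor, or its projection to some two factors is the graph of an isomorphism.
 \item\label{f:burnside} (Burnside) An absolutely irreducible linear group of dimension $d$ and exponent $e$ has order at most $e^{d^3}$. By lifting to determinant $1$, a projective one has order at most $(ed)^{d^3}$.
 \item\label{f:jordan} (Jordan) Every finite subgroup of $\GL_t(\RR)$ has an abelian normal subgroup whose index is at most a computable function of $t$.
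\end{enumerate}

Groups are given by generating permutations, and actions by the images of the generators.
We use the standard polynomial-time algorithms for orders, membership, blocks, pointwise stabilizers, preimages, chief series and the simple factors of chief factors \cite{KantorL90,Seress03}.
Over finite fields of small characteristic, radicals and Wedderburn decompositions of algebras, composition series of modules and module isomorphisms can be computed efficiently and deterministically \cite{Ronyai90,BL08}.

\paragraph{Families}
A \emph{family} for $\Gamma$ is a list $x = (x_i)$ of elements of a set on which $\Gamma$ acts.
Examples are families of vectors and of \emph{strings}, i.e., functions on an explicit permutation domain.
If the action is trivial we speak of \emph{labels}.
To \emph{solve} $x$ is to compute all sets $\Iso(x_i,x_j) \coloneqq \{\gamma \in \Gamma \mid x_i^\gamma = x_j\}$, each of which is empty or a coset.
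The family is \emph{trivial} if all of them equal $\Gamma$.
A family $y$ is \emph{derived} from $x$ if $\Iso(x_i,x_j) \subseteq \Iso(y_i,y_j)$ for all $i,j$.
We use four simple principles.

\emph{Progress.}
Suppose a derived family $y$ has been solved.
We may split the list according to the orbits of the $y_i$.
Within one part $y_i = y_1^{\gamma_i}$, and we may replace $x_i$ by $x_i^{\gamma_i^{-1}}$ and $\Gamma$ by the stabilizer $H$ of $y_1$.
This makes $y$ trivial, and we say that we \emph{normalize} $y$.
To \emph{make progress} on $x$ is to solve a non-trivial derived family.
This yields a non-trivial derived family of labels, or one of cosets $H\gamma_i$ of a proper subgroup.
Polynomially many progress steps, each followed by normalization, solve $x$.

\emph{Restriction and sections.}
Let $A \leq \Gamma$ have small index, and let $t$ range over representatives of the cosets $tA$.
The family $x\res A \coloneqq (x_i^t)_{i,t}$ for $A$ is trivial only if $x$ is, and solving it solves $x$.
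A family $z$ derived from $x\res A$ defines \emph{sections} $\hat z_i\colon ta \mapsto z_{i,t}^a$.
These are functions on $\Gamma$, stored by their values on the representatives, and $\Gamma$ acts on them by $\hat z^\gamma(g) = \hat z(\gamma g)$.
The family $\hat z$ is derived from $x$, and it is trivial only if $z$ is.
Sections with values in a module form the induced module.

\emph{Frattini argument.}
Suppose we can solve families for $M \nor \Gamma$, and all $x_i$ lie in one $\Gamma$-invariant $M$-orbit.
Then we can solve $x$.
Indeed, the stabilizer of $x_1$ is generated by its stabilizer in $M$ and the generators of $\Gamma$, each corrected by an element of $M$.

\emph{Irreducible pieces.}
Let $x$ be a non-trivial family in a module or an affine space.
Take a composition series of the direction space, and pass to the smallest quotient in which the family is non-trivial.
There it lies in an invariant affine space over one composition factor.
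We call this an \emph{irreducible piece} of $x$.

\section{Allowing Abelian Factors of Any Size}\label{sec:groups}

Throughout this section all groups under consideration act through members of $\CG_s$.
We first treat subgroups of direct products of bounded groups, and then reduce the general case to them.

\subsection{Thin Actions}

An action of $\Gamma$ is \emph{thin} if we are given normal subgroups $K_1,\dots,K_r$, each of index at most some bounded $k \geq 2$, whose intersection acts trivially.
Put $N_j \coloneqq K_{j+1} \cap \dots \cap K_r$, so that $N_r = \Gamma$.
Then $N_j/N_{j-1}$ has order at most $k$ and is centralized by $K_j$.
Hence every non-trivial quotient of a subgroup of $\Gamma/N_0$ has exponent dividing $k!$, and has a non-trivial normal subgroup of order at most $k$ whose centralizer has index at most $k$.
In particular, maximal subgroups of these groups have index at most $k$.

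\begin{lemma}\label{la:thin}
 Families of vectors under a thin linear action over $\FF_p$, where $p$ is small, can be solved efficiently.
\end{lemma}

\begin{proof}
 We make progress on a non-trivial family $x$.
 All subgroups of $\Gamma$ below contain $N_0$.

 \begin{claim}
  It suffices to make progress on $x\res A$ for some $A$ of small index.
 \end{claim}
 \begin{proof}
  By walking up a maximal chain, we may assume $A$ is maximal, so $|\Gamma:A| \leq k$.
  Progress gives labels, or cosets of some $H < A$.
  Replacing $H$ by the largest proper subgroup of the form $H(N_j \cap A)$, we get $|A:H| \leq k$.
  In both cases the sections have orbits of size at most $k^k$, so we solve them by listing the orbits.
 \end{proof}

 \emph{Step 1: an irreducible module.}
 Pass to an irreducible piece $\Aff$ over a module $U$.
 We may assume the action on $\Aff$ is non-trivial, and we let $N_j$ be the first term that acts non-trivially.
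 It induces at most $k$ maps $\nu$, which commute with $K_j$.
 If they are all translations, then $|U| \leq k$ and we are done.
 Otherwise $N_j$ fixes no non-zero vector of $U$.
 So $u \mapsto (u^\nu - u)_\nu$ is an injective $K_j$-equivariant map into a power of $U$, which is a semisimple $K_j$-module.
 Restricting to $A \coloneqq K_j$ and projecting to a suitable summand, we get a non-trivial family in an irreducible module, again called $U$, over $F \coloneqq \FF_p$.

 \emph{Step 2: a tensor product.}
 Let $\Lambda_j \subseteq \End_F(U)$ be the $F$-algebra spanned by $N_j \cap A$.
 It is semisimple.
 Suppose its center has dimension $e > 1$.
 Take a homogeneous component $U_1$, on which the center acts as a field $F'$.
 Replace $A$ by the subgroup that fixes $U_1$ and centralizes $F'$, which has index at most $e$ and acts semisimply on $U_1$.
 Replace $F$ by $F'$, and replace $U$ by an irreducible summand of $U_1$ in which the restricted family is non-trivial.
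 This divides $\dim_F U$ by at least $e$, so the total index of all repetitions is small.

 In the end every $\Lambda_j$ is a full matrix algebra $\End(Y_j)$ over $F$, with $Y_0 = F$ and $Y_r = U$.
 The group $A$ acts projectively on each $Y_j$, and $\dim Y_j \leq k\dim Y_{j-1}$.
 For $j' < j$ it preserves a decomposition $Y_j = X \otimes Y_{j'}$.

 \emph{Step 3: removing tensor factors.}
 If $\dim U = 1$, the group induced on $U$ is bounded.
 If some of the vectors are zero, this gives non-trivial labels.
 So assume neither holds.
 Call a subspace of $F^2 \otimes Y_j$ \emph{mixed} if it is not of the form $V_0 \otimes Y_j$.
 We maintain an index $j$, a subgroup $A'$ with $N_j \cap A \leq A' \leq A$, and a family of mixed subspaces $V_i \leq F^2 \otimes Y_j$ derived from $x\res A'$.
 Such a family is non-trivial because $A'$ is absolutely irreducible on $Y_j$.
 Initially $j = r$, and we take the lines spanned by $e_1 \otimes u_i$, where the $u_i$ are our vectors.

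 If $\dim Y_j \leq k^3$, then $A'$ induces a bounded group by \ref{f:burnside}, and we solve the family.
 Otherwise choose $j' < j$ such that $Y_j = X \otimes Y$ with $Y = Y_{j'}$ and $k^2 \leq \dim X < k^3$.
 The image $P$ of $A'$ in $\PGL(X)$ is bounded, again by \ref{f:burnside}.
 Whether two subspaces of $F^2 \otimes X \otimes Y$ are equivalent under $\GL(Y)$ is a module isomorphism problem, since a subspace is a space with $2\dim X$ linear maps to $Y$.
 The group $A'$ permutes the equivalence classes through $P$.
 So we can solve the family of classes of the $V_i$, and we are done unless it is trivial.

 Suppose it is trivial.
 Let $\Phi$ be the group of pairs $(\pi,g) \in \GL(X) \times \GL(Y)$ such that $\pi$ represents an element of $P$ and $1 \otimes \pi \otimes g$ fixes $V_1$.
 Then $\Phi$ maps onto $P$.

 \begin{claim}
  We can find $P_0 \leq P$ of index at most $k^2$ whose preimage in $\Phi$ fixes a mixed subspace $V' \leq F^2 \otimes Y$.
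 \end{claim}
 \begin{proof}
  The group $\Phi$ normalizes the algebra $\CC$ of all $g \in \End(Y)$ such that $1 \otimes 1 \otimes g$ maps $V_1$ into itself.
  If $\CC = \End(Y)$, then $V_1 = V_0 \otimes Y$ for a $P$-invariant $V_0 \leq F^2 \otimes X$, and $V_1$ would not be mixed.
  If $\CC$ has a radical $R \neq 0$, take $V' = e_1 \otimes YR$ and $P_0 = P$.
  Otherwise the centralizer $\CB$ of $\CC$ in $\End(Y)$ is semisimple and larger than $F$, and $\Phi$ acts on it through $P$.
  It suffices to fix a non-scalar $\beta \in \CB$, since the graph of $\beta$ is mixed.

  Suppose the center $Z$ of $\CB$ is larger than $F$.
  Some subgroup of index at most $k$ is intransitive on the primitive idempotents of $Z \otimes \overline F$.
  It fixes a subspace of $Z$ of dimension at least $2$.

  Now suppose $Z = F$, so $\CB$ is a matrix algebra.
  We may assume $P$ acts non-trivially on it.
  Then $P$ induces a non-trivial automorphism of order $e \leq k$ whose centralizer has index at most $k$.
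  This automorphism is conjugation by a non-scalar $\beta$, and $\beta^e$ is a scalar.
  The centralizer multiplies $\beta$ by $e$-th roots of unity, so a subgroup of index at most $k^2$ fixes $\beta$.
  In both cases we find $P_0$ by trying all subgroups of $P$.
 \end{proof}

 Let $A''$ be the preimage of $P_0$ in $A'$; it contains $N_{j'} \cap A$.
 Write each member of the family restricted to $A''$ as $V_1^g$ with $g \in \GL(Y)$, and replace it by $V'^g$.
 If $\pi \otimes a \in A''$ maps $V_1^g$ to $V_1^{g'}$, then $(\pi,gag'^{-1}) \in \Phi$ lies over $P_0$, so $a$ maps $V'^g$ to $V'^{g'}$.
 Thus the new family is derived, and we continue with $j'$ and $A''$.
 Since $|A':A''| \leq \dim X$, the total index in this step is at most $\dim U$.
\end{proof}

\begin{lemma}\label{la:primitive}
 In a primitive group $P \in \CG_s$ of degree $b$, one can efficiently find a subgroup of index at most $b^4$ whose action is thin.
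\end{lemma}

\begin{proof}
 We write the socle as $V_1 \times \dots \times V_r$, where $P$ permutes the factors and $r \leq \log b$.
 If the socle is non-abelian, we take its simple factors and use \ref{f:pyber}.
 Then $P$ acts faithfully on their disjoint union.
 Otherwise $P = V \rtimes H$ is affine.
 We take an $H$-invariant decomposition $V = \bigoplus V_i$ such that the group $H_1$ induced on $V_1$ by its stabilizer is a primitive linear group.
 Then $P$ acts faithfully on the disjoint union of the spaces $V/\bigoplus_{j \neq i}V_j$.
 To find the decomposition, note that $H$ is imprimitive exactly if the linear matroid on some non-zero orbit is disconnected.
 The components then span a decomposition, which we refine recursively.
 Let $Q$ be the group induced on the $r$ factors.

 Suppose first that $|V_1|$ is bounded.
 We find a normal subgroup of $Q$ of index at most $2^r \leq b$ with bounded orbits.
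 Its preimage has bounded orbits in the faithful action above, and so it is thin.
 Fix a sufficiently large bounded $k_0$.
 On each orbit of size $r' > k_0$ take a maximal chain of block systems, and let $\ell$ be the least block size above $k_0$.
 By \ref{f:bcp}, the kernel on the next finer system has index at most $(c\ell^c)^{r'/\ell} \leq 2^{r'}$.
 We intersect these kernels.

 It remains to treat the affine case with $|V_1|$ above a suitable bounded threshold.
 We show that $|H_1| \leq |V_1|^2$.
 As $|Q| \leq c^r \leq b$, this gives $|P| \leq b^4$, and the trivial subgroup will do.

 Let $d \coloneqq \dim V_1 \leq \log|V_1|$.
 All normal subgroups of $H_1$ act homogeneously.
 So a maximal abelian normal subgroup $Z$ spans a field, $|Z| < |V_1|$, and its centralizer $C$ has index at most $d$.
 The Fitting subgroup $D$ of $C$ has center $Z$.
 It has class at most $2$, since otherwise the last but one non-trivial term of its lower central series would be abelian and not central.
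 Representatives of $D/Z$ are eigenvectors for conjugation by $D$ with distinct characters.
 So they are linearly independent and $|D/Z| \leq d^2$.
 Hence $D$ has at most $d^{8\log d}$ automorphisms that fix $Z$ pointwise.
 The layer of $C$ acts faithfully on a tensor product with one factor of dimension at least $2$ per component, so it has at most $\log d$ components.
 As $C/Z$ acts faithfully on the generalized Fitting subgroup,
 \[|H_1| \leq d \cdot |V_1| \cdot d^{8\log d} \cdot (s!\,d)^{\log d} \leq |V_1|^2. \qedhere\]
\end{proof}

\subsection{Subnormal Cores}

For $A \leq \Gamma$ of small index, take a maximal chain $\Gamma = A_0 > \dots > A_\ell = A$.
Let $K_i$ be the kernel of $A_{i-1}$ on the cosets of $A_i$.
Define $L(A) \coloneqq K_1 \cap \dots \cap K_\ell$, and $L(\Gamma) \coloneqq \Gamma$.

\begin{lemma}\label{la:core}
 $L(A)$ is the largest subnormal subgroup of $\Gamma$ contained in $A$.
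 If $A$ is maximal in $A' \leq \Gamma$, then $L(A) \nor A'$, and one can efficiently find a subgroup of index at most $|\Gamma:A|^4$ in $A'$ whose action on $A'/L(A)$ is thin.
\end{lemma}

\begin{proof}
 Each $K_1 \cap \dots \cap K_i$ is normal in its predecessor, so $L(A)$ is subnormal.
 Let $X \leq A$ be subnormal in $\Gamma$.
 Its image in the primitive group $A_{i-1}/K_i$ fixes a point, and by \ref{f:wielandt} it is normalized by a transitive subgroup.
 So $X \leq K_i$.
 In particular $L(A)$ does not depend on the chain, and we may take $A_{\ell-1} = A'$.
 Then $A'/L(A)$ embeds into $\prod_i A_{i-1}/K_i$, and we apply Lemma~\ref{la:primitive} to each factor.
\end{proof}

\begin{lemma}\label{la:local}
 Let $L \nor A \leq \Gamma$ with $L$ subnormal in $\Gamma$, and let $W$ be an $\FF_pA$-module on which $L$ acts trivially.
 Let $U$ be a composition factor of the module induced from $W$, and let $\Aff$ be an affine $\Gamma$-space over $U$.
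 \begin{enumerate}[label=(\alph*)]
  \item A point $u \in \Aff$ is determined by the images of the points $u^t$ in $\Aff/[U,L]$, where $t$ ranges over representatives of the cosets $tA$.
  \item Let $M$ be the lowest term of a chief series of $\Gamma$ that acts non-trivially on $\Aff$.
   Then $M$ acts as the group of all translations, or $L$ acts trivially on $\Aff/[U,L]$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (a) The module $U$ is a composition factor of the permutation module on the cosets of $L$.
 We show by induction on the subnormal depth that every such factor has a non-zero $L$-fixed vector.
 If $L \leq H \nor \Gamma$, then the permutation module restricted to $H$ is a sum of conjugates of the one for $H$.
 By Clifford's theorem, $U$ contains a composition factor of the latter, and induction applies.
 As $L$ acts semisimply, we get $[U,L] \neq U$.
 So $[U,L]$ contains no non-zero $\Gamma$-submodule, which is the assertion.

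 (b) After factoring out the previous term, $M$ is a minimal normal subgroup.
 If it centralizes $U$, it induces all translations by irreducibility.
 Otherwise it fixes no non-zero vector of $U$.
 Then $M$ is not a $p$-group, so none of its normal subgroups has a quotient of order $p$.
 By \ref{f:wielandt}, $M$ normalizes $L$.
 So it acts on $U/[U,L]$, again without non-zero fixed vectors.
 The group $L$ acts on $\Aff/[U,L]$ through an $M$-equivariant homomorphism $\tau\colon L \to U/[U,L]$.
 Since $[L,M] \leq L \cap M \leq \ker\tau$, the image of $\tau$ is fixed by $M$.
 Hence $\tau = 0$.
\end{proof}

Finally, let $H < A$ and fix a chief series of $A$.
There is a unique factor $N/N^-$ with $HN^- \neq A = HN$, which we call \emph{critical}.
It acts transitively on the set $\Delta$ of cosets of $HN^-$.
If it is abelian, then $\Delta$ is an affine space over it.
Otherwise, map a point of $\Delta$ to the collection of its orbits under all products of all but one or two of the simple factors.
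This is an equivariant map to strings on a small set on which $N^-$ acts trivially, and it is not constant by \ref{f:scott}.
In both cases we call the resulting map on the cosets of $H$ the \emph{critical map}.

\subsection{Strings}

\begin{theorem}\label{thm:strings}
 Families of strings under a permutation group in $\CG_s$ can be solved efficiently.
\end{theorem}

\begin{proof}
 Let $x$ be a non-trivial family of strings for $\Gamma \leq \Sym(\Omega)$.
 Fix a chief series of $\Gamma$, and let $\CT$ be the set of simple direct factors of its non-abelian factors.
 We describe a \emph{round} that either makes progress, or derives a non-trivial family of strings on a set of size $f(s)|\CT|^{\CO(1)}$ on which $\Gamma$ is not faithful.
 In the second case we start a new round with the induced group.
 Its order is smaller, and $|\CT|$ does not grow.
 So there are few rounds and all domains stay small.

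 For $J \subseteq \CT$, let $\Gamma_J$ consist of the elements that normalize each member of $J$, and $C_J$ of those that centralize each member.

 \begin{claim}\label{cl:identify}
  Let $X^- \leq X \leq L(A)$ be normal subgroups of $A$ such that $X/X^-$ is non-abelian simple.
  Then $X/X^-$ is $A$-equivariantly isomorphic to a member of $\CT$ that is normalized by $A$.
 \end{claim}
 \begin{proof}
  Intersect the chief series with $L(A)$.
  Each factor is subnormal in a chief factor of $\Gamma$, so it is abelian or a product of members of $\CT$.
  Now apply the Jordan-H\"older theorem with $A$ as operator group.
 \end{proof}

 The isomorphism can be found by exhaustive search.
 A round proceeds in \emph{stages}.
 A stage consists of a set $J \subseteq \CT$, a subgroup $A \leq \Gamma_J$, and a non-trivial family $z$ derived from $x\res A$ on which $L(A) \cap C_J$ acts trivially.
 It has one of three types.
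 \begin{enumerate}[label=(\arabic*),start=0]
  \item $J = \emptyset$, and $z$ consists of vectors of small dimension.
  \item $J = \{T\}$, and $z$ consists of points of a primitive $A$-set of size at most $s$ whose kernel centralizes $T$.
  \item $J = \{T,T'\}$, and $z$ lies in one $A$-invariant class of isomorphisms $T \to T'$ modulo inner automorphisms.
 \end{enumerate}
 We encode labels, points of small sets and strings by indicator vectors over $\FF_2$, and affine points by adding a coordinate.
 So $z$ can always be viewed as a family of vectors.
 For the first stage, choose $\alpha \in \Omega$ such that the values $x_i^\gamma(\alpha)$ are not all equal.
 They are labels for $A \coloneqq \Gamma_\alpha$.

 \begin{claim}
  If $A \neq \Gamma_J$, we can efficiently make progress or reach a stage with smaller index $|\Gamma:A|$.
 \end{claim}
 \begin{proof}
  Choose $A' \leq \Gamma_J$ in which $A$ is maximal.
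  Put $b \coloneqq |A':A|$ and $L_0 \coloneqq L(A) \cap C_J \nor A'$.
  Note that $\Gamma_J/C_J$ is bounded.
  So by Lemmas~\ref{la:core} and~\ref{la:thin} and restriction, we can solve every family of vectors for $A'$ on which $L_0$ acts trivially.

  We maintain $L \nor A'$ with $L_0 \leq L \leq L(A')$, and a non-trivial family of vectors derived from $x\res A'$ on which $L$ acts trivially.
  Initially $L = L_0$, and we take the sections of $z$ over $A'$.
  Solve the family.
  If this gives labels, we have a stage of type 0 for $A'$.
  Otherwise we get cosets of some $H$ with $L \leq H < A'$.
  Take a chief series of $A'$ through $L$ and $L(A')$, with critical factor $N/N^-$ and coset space $\Delta$ as above.
  Note that $L \leq N^-$.

  \emph{Case 1: $L(A') \leq N^-$.}
  The critical map gives a stage of type 0 for $A'$.

  \emph{Case 2: $N \leq L(A')$, and $W \coloneqq N/N^-$ is abelian.}
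  The sections over $\Gamma$ with values in $\Delta$ form an affine space over the module induced from $W$.
  Pass to an irreducible piece $\Aff$ over $U$.
  If $\Gamma$ acts trivially on it, we have made progress.
  Otherwise apply Lemma~\ref{la:local} to $N \nor A'$, which is subnormal in $\Gamma$ and centralizes $W$.
  If $M$ induces all translations, we solve the piece by linear algebra and the Frattini argument.
  If not, then restricting to $A'$ and projecting to $\Aff/[U,N]$ gives a non-trivial family on which $N$ acts trivially.
  Its dimension is at most $|\Omega|\log|\Gamma|$.
  We repeat with $L \coloneqq N$, which happens at most $\log|\Gamma|$ times.

  \emph{Case 3: $N \leq L(A')$, and $N/N^- = F_1 \times \dots \times F_\rho$ with non-abelian simple $F_i$.}
  The group $L(A)/L_0$ is subnormal in $\prod_{T \in J}\Aut(T)$ or, more simply, is a normal subgroup of the group that $A'$ induces on the members of $J$.
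  Since $L(A)$ is subnormal in $\Gamma_J$, it induces on each $T \in J$ either no automorphisms or all inner ones.
  So the non-abelian chief factors of $A'$ in $L(A)/L_0$ are simple.
  Also, $L(A')/L(A)$ embeds as a normal subgroup into a primitive group of degree $b$.
  By \ref{f:pyber}, $\rho \leq \log b$.
  Hence the normalizer $A''$ in $A'$ of one or two of the $F_i$ has index at most $\max(\rho,\rho(\rho-1)) < b$, and $|\Gamma:A''| < |\Gamma:A|$.
  Moreover $N \leq L(A'')$.
  We apply \ref{f:scott} to a point stabilizer of $N/N^-$ on $\Delta$.

  Suppose its projection to $F_1 \times F_2$ is the graph of an isomorphism.
  Then every point of $\Delta$ determines an isomorphism $F_1 \to F_2$.
  These are conjugate under $N$, and none is fixed by $N$.
  By Claim~\ref{cl:identify} we get a stage of type 2 for $A''$.

  Suppose instead that its projection to $F_1$ is proper.
  The orbits of $F_2 \times \dots \times F_\rho$ form an $A''$-set of size between $2$ and $s$ on which $F_1$ is transitive.
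  Pass to a primitive quotient of this set.
  The image of $N$ is a minimal normal subgroup of the induced group, isomorphic to $F_1$, and Claim~\ref{cl:identify} identifies it with some $T \in \CT$.
  If $L(A'') \cap C_{\{T\}}$ acts trivially, we have a stage of type 1.
  Otherwise its image is a non-trivial normal subgroup that centralizes $F_1$.
  Then both subgroups are regular, and each point stabilizer in their product is the graph of an isomorphism between them.
  Claim~\ref{cl:identify} applies to the second subgroup too, and we have a stage of type 2.
 \end{proof}

 After at most $|\Omega|$ stages we have $A = \Gamma_J$.
 In type 0 this means $L(A) = \Gamma$, so $z$ consists of labels and we have made progress.

 In type 1, let $M/M^-$ be the chief factor containing $T$.
 Then $M \leq L(A)$.
 So $M$ acts on the primitive set through $T$, and it acts non-trivially, hence transitively.
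 A section has one coordinate for each simple factor of $M/M^-$, and the factors act on their coordinates independently.
 The Frattini argument solves the family of sections.

 In type 2, let $E$ be the orbit of $(T,T')$, viewed as the edge set of a directed graph.
 A section $\phi$ assigns to each $e \in E$ an isomorphism $\phi_e$ from its tail to its head, in a prescribed class modulo inner automorphisms.
 By symmetry, assume that the chief factor $M/M^-$ containing $T'$ is not above the one containing $T$.
 Then $M$ fixes every edge.
 An element of $M/M^-$ that maps one section to another is determined, on each connected component, by one of its coordinates.
 So we can solve families of sections for $M$.
 If the family of $M$-orbits of our sections is trivial, the Frattini argument makes progress.
 Otherwise we end the round by deriving non-trivial strings on a set on which $M$ acts trivially.

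 If $T$ lies in a higher chief factor, then the $M$-orbit of $\phi$ is determined by the maps $\phi_e\phi_{e'}^{-1}$ for edges $e,e'$ with a common head.
 These maps form the required string.

 So suppose $T$ and $T'$ both lie in $M/M^-$.
 Consider walks that may use edges in either direction and may pause.
 A section $\phi$ assigns to each walk the composite isomorphism along it.
 Call two walks of length $\lambda$ \emph{$\phi$-equivalent} if they have the same ends and the same composite.
 Suppose that for length $\lambda$ this relation is the same for all our sections and is $\Gamma$-invariant, as it is for $\lambda = 0$.
 Then $\Gamma$ acts on the set $X_\lambda$ of its at most $|\CT|^2s!$ classes, and $M$ acts trivially.
 For length $\lambda+1$, the relation is described by a binary relation on pairs consisting of a class in $X_\lambda$ and a step.
 This is a string, and we stop if the family of these strings is non-trivial.

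 Otherwise we reach $\lambda = 2|\CT|$.
 For each vertex $T_0$, a section now defines a map from the classes of closed walks at $T_0$ to $\Aut(T_0)$.
 Record this map up to conjugation by $T_0$.
 The records form a subset of a set of size $f(s)|\CT|$ on which $M$ acts trivially.
 They determine the $M$-orbit.
 Indeed, given two sections with equal records, we can use $M$ to make the maps equal at one root in each component, and to make the sections agree on a spanning forest.
 The fundamental cycles then force agreement on all edges.
 So the family of records is non-trivial.
\end{proof}

As usual, the theorem lets us intersect cosets of two $\CG_s$-groups $H_1,H_2 \leq \Sym(\Omega)$.
We let $H_1 \times H_2$ act on $\Omega \times \Omega$ and compare the graphs of two permutations.

\subsection{Sets of Strings and Cosets}

\begin{theorem}\label{thm:multisets}
 For a permutation group $\Gamma \in \CG_s$, the following can be solved efficiently:
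 \begin{enumerate}[label=(\alph*)]
  \item families of sets of strings, and
  \item families of multisets whose elements are taken from a family that has already been solved.
 \end{enumerate}
\end{theorem}

\begin{proof}
 (a) We construct a small invariant collection $\CF$ of subsets of the domain $\Omega$.
 It contains $\Omega$, and each of its non-singleton members is the union of two smaller members.

 For a thin action, order the orbits and take their initial unions.
 In each orbit take a maximal chain of block systems, and add all unions of blocks with a common parent.
 Each parent has boundedly many children, so this gives $f(s)|\Omega|$ sets.
 For a primitive group, take all translates of the collection for the subgroup from Lemma~\ref{la:primitive}.
 In general, take initial unions of orbits and maximal chains of block systems, and use the collection for a primitive group on the children of each block, chosen equivariantly.

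 Given a non-trivial family of sets of strings, consider for each set the restrictions of its strings to the members of $\CF$ of size $j$.
 Take the least $j$ for which these sets form a non-trivial family.
 If $j = 1$, they are strings themselves.
 Otherwise, the restrictions to smaller members form one small invariant set $R$.
 The pairs in $R^2$ whose union is a restriction of size $j$ give a non-trivial family of strings.
 In both cases Theorem~\ref{thm:strings} makes progress.

 (b) We need two preparations.

 \begin{claim}\label{cl:sections}
  If a family for a subgroup $A$ of small index has been solved, we can solve its sections.
 \end{claim}
 \begin{proof}
  The $A$-orbits of the values of a section form a string on the cosets of $A$, and we normalize these strings.
  The action of $\Gamma$ on sections factors through its embedding into the wreath product of $A$ with the group induced on the cosets.
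  This wreath product lies in $\CG_s$, and its base group is transitive on the sections with the given string.
  Solve the family for it by the Frattini argument, and intersect with $\Gamma$.
 \end{proof}

 \begin{claim}\label{cl:affine}
  Let $A \leq \Gamma$ act on an affine space given by an abelian critical factor $W$.
  Then families of sets of points can be solved efficiently.
 \end{claim}
 \begin{proof}
  Try all images of one point of a set, and use it as the origin.
  By coset intersection it remains to solve sets of vectors in $W$.

  First note that sets of vectors can be solved under a thin action.
  Take the largest $j$ for which the sets of $N_j$-orbits met by the given sets form a non-trivial family; these are computed by Lemma~\ref{la:thin}.
  If $j = r$, they are labels.
  Otherwise they are subsets of a small invariant set, since an $N_{j+1}$-orbit consists of at most $k$ orbits of $N_j$.
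  So Theorem~\ref{thm:strings} makes progress.

  Now go through the orbits of $A$ on the permutation domain, each along a maximal chain of block systems.
  The kernels form a normal series whose factors embed into powers of primitive groups.
  Refine it using chief series of these primitive groups.
  By the Jordan-H\"older theorem, $W$ is a composition factor of a module induced from a chief factor of one of them.
  That primitive group is the action of a block stabilizer $B'$ on the cosets of a maximal subgroup $B$.
  So Lemma~\ref{la:local}(a) applies, inside $A$, to $L \coloneqq L(B) \nor B'$.

  Restrict the family to $B'$ and project the sets to $W/[W,L]$.
  We can solve the result by Lemma~\ref{la:core} and the thin case, and we normalize its sections by Claim~\ref{cl:sections}.
  Now the projections of the vectors, over all cosets of $B'$, range over one small invariant set.
  Each vector is determined by its projections, so it can be viewed as a string on that set, and (a) applies.
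 \end{proof}

 A multiset is described by one set for each orbit and each multiplicity.
 So it suffices to make progress on a non-trivial family of sets of cosets of a subgroup $H$.
 When $\Gamma$ shrinks, we solve the family of elements again by coset intersection.

 Build a chain $\Gamma = H_0 > \dots > H_\ell = H$ by letting $H_{j+1}$ be the stabilizer of the image of $H$ under a critical map for $H < H_j$.
 The cosets of $H_{j+1}$ in $H_j$ then form an affine space as in Claim~\ref{cl:affine}, or they are represented faithfully by strings.
 We may assume our sets are non-empty.
 Take the least $j$ for which their images among the cosets of $H_{j+1}$ form a non-trivial family.
 Then each set meets all cosets of $H_j$, so $H_j$ has small index.
 Restrict to $H_j$, and keep only the cosets of $H_{j+1}$ that lie inside $H_j$.
 This family is non-trivial, and (a) or Claim~\ref{cl:affine} solves it.
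 Claim~\ref{cl:sections} then makes progress.
\end{proof}

\section{Structure Theory and Small Eigenspaces}\label{sec:overview}

We now turn to graphs.
Let $G$ be stable.
Its \emph{flip} $G^*$ is obtained by complementing the edges between two color classes, possibly equal, whenever more than half of the pairs of distinct vertices between them are adjacent.
For color classes $Y,Y'$ and $0 \leq R \leq n$, let $B(Y,Y',R)$ be the $0/1$-matrix on $Y \times Y'$ that marks the pairs at distance at most $R$ in $G^*$.
It belongs to the coherent algebra.

\begin{definition}
 Let $B = B(Y,Y',R)$, let $p$ be its density, and let $B_0$ be obtained by subtracting $p$ from every entry.
 The triple $(Y,Y',R)$ is \emph{$\delta$-irregular} if the spectral norm of $B_0$ exceeds $\delta\sqrt{|Y||Y'|}$.
 The graph $G$ is \emph{$\delta$-uniform} if it has no $\delta$-irregular triple.
\end{definition}

The algorithm is driven by the following dichotomy.

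\begin{lemma}\label{la:dichotomy}
 From $h$ one can compute a rational $\delta > 0$ with the following property.
 Let $G$ be stable and $\delta$-uniform with at least two vertices, and suppose $G^*$ is connected.
 Then
 \begin{enumerate}[label=(\alph*)]
  \item every $h$-vertex graph is a vertex-minor of $G$, and
  \item $K_{h,h}$ is a subgraph of $G$, or every $h$-vertex graph is an induced minor of $G$.
 \end{enumerate}
\end{lemma}

So in our classes, a uniform graph falls apart when it is flipped.
An irregular triple, on the other hand, lets us split $Y$.
The matrix $B_0B_0^\tr$ has trace at most $|Y||Y'|$, and its largest eigenvalue exceeds $\delta^2|Y||Y'|$.
So its top eigenspace has dimension at most $t \coloneqq \lfloor\delta^{-2}\rfloor$.
Project the unit vector of each $y \in Y$ to this eigenspace.
The resulting points are not all equal, because the eigenspace is orthogonal to the all-ones vector.

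We view the set of these points as a \emph{point structure}: each pair is colored by the rank of its distance in the increasing list of all distances.
This structure is isomorphism-invariant.
It can be computed exactly in polynomial time by linear algebra over the number field generated by the eigenvalue.
Its automorphisms are isometries.
By \ref{f:jordan} we can fix $s$, computable from $t$, such that $\CG_s$ contains $\Sym(3^t)$ and the isometry groups of all finite subsets of $\RR^t$.
The packing argument in the next lemma is from \cite{EP97,Neuen26}.

\begin{lemma}\label{la:points}
 The isomorphisms between two point structures of dimension at most $t$ can be computed efficiently.
\end{lemma}

\begin{proof}
 A \emph{$j$-cluster} is a component of the graph formed by the pairs of rank at most $j$.
 We compute the isomorphisms between all $j$-clusters by induction on $j$, starting from singletons.
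 Let $d$ be the distance of rank $j$.
 Points in distinct $(j-1)$-clusters have distance at least $d$.
 By comparing volumes of balls of radius $d/2$ and $3d/2$, each point is at distance $d$ from at most $3^t$ other $(j-1)$-clusters.

 To compare two $j$-clusters, fix a $(j-1)$-cluster in the first and try all its images.
 Grow the two sets in parallel, maintaining a coset of isomorphisms between them.
 In one step, attach to each point a private copy of each outside $(j-1)$-cluster at distance $d$ from it.
 Use Theorem~\ref{thm:strings} to keep the maps that respect the isomorphism types of these attachments, and extend them to the copies in all possible ways.
 The resulting group lies in $\CG_s$.
 Use the theorem again, on pairs, to keep the maps that preserve the distance ranks of the originals, including equality.
 These induce the isomorphisms of the enlarged sets that extend the old ones.
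\end{proof}

\section{Finding Paths That Do Not Touch}\label{sec:paths}

This section proves Lemma~\ref{la:dichotomy}.
Let $F$ be a graph without isolated vertices.
A \emph{model} of $F$ consists of connected vertex sets $Z_a$, one for each $a \in V(F) \cup E(F)$.
Two of them touch if and only if they belong to a vertex and an incident edge.
A \emph{reserve} for the model is an independent set that touches no $Z_a$ and contains a vertex of every color occurring in the model.

\begin{lemma}\label{la:model}
 Let $q \coloneqq 12|E(F)|$, $\varepsilon \coloneqq 1/(100q^2)$ and $\delta \leq \varepsilon^{q^2}/q^2$.
 Under the hypotheses of Lemma~\ref{la:dichotomy}, all color classes have size at least $1/\delta$, and $G^*$ contains a model of $F$ with a reserve.
\end{lemma}

\begin{proof}
 A singleton class would be isolated in $G^*$.
 So uniformity of the triples $(Y,Y,0)$ gives $|Y| \geq 1/\delta$.
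 Let $R$ be least such that some $B = B(Y,Y',R)$ has density $p \geq \varepsilon$.
 It exists because $G^*$ is connected, and $R \geq 1$.

 Suppose $R = 1$.
 Choose independent uniform vertices: one in $Y$ for each vertex of $F$, one in $Y'$ for each edge, and one more in each of $Y$ and $Y'$.
 These are at most $q$ choices.
 We want exactly the pairs given by incidences to be at distance at most $1$.
 Each single requirement has probability at least $\varepsilon$, since in $G^*$ all densities for distance at most $1$ are at most $1/2 + \delta$.
 In the expected product of the indicators, replace one factor at a time by its mean.
 With all other vertices fixed, the remaining factors split into a function of one end times a function of the other.
 So by uniformity each replacement changes the expectation by at most $\delta$.
 The success probability is therefore at least $\varepsilon^{q^2} - \binom{q}{2}\delta > 0$.

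 Now suppose $R \geq 2$.

 \begin{claim}\label{cl:close}
  All but an $\varepsilon$-fraction of the pairs in $Y^2$ have distance at most $2R$.
 \end{claim}
 \begin{proof}
  As $B$ has constant row and column sums, each entry of $BB^\tr$ exceeds that of $B_0B_0^\tr$ by $p^2|Y'|$.
  The squared Frobenius norm of $B_0B_0^\tr$ is at most $\delta^2|Y|^2|Y'|^2$.
  So the fraction of zero entries in $BB^\tr$ is at most $\delta^2/p^4 \leq \varepsilon$.
 \end{proof}

 A \emph{random path} is a uniformly chosen shortest path between two independent uniform vertices of $Y$.
 Its \emph{type} is its sequence of colors.

 \begin{claim}\label{cl:touch}
  Condition a random path on a type of length at most $2R$.
  Then it touches any fixed path of length at most $2R$ with probability at most $49\varepsilon$.
 \end{claim}
 \begin{proof}
  We first show that its $i$-th vertex is uniform in its color class.
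  Let $M_1$ and $M_2$ count the walks that follow the type up to position $i$ and from position $i$, respectively.
  Let $D(u,w)$ be the reciprocal of the number of shortest $u$-$w$-paths if their length is that of the type, and $0$ otherwise.
  The probability that the $i$-th vertex is $v$ is proportional to $(M_1^\tr DM_2^\tr)(v,v)$.
  This matrix is in the coherent algebra, so its diagonal is constant on the class.

  Let $\rho \coloneqq \lfloor (R-2)/2\rfloor$.
  Since $2R+1 \leq 7(2\rho+1)$, each path has at most $7$ positions such that all its vertices are within distance $\rho$ of one of them.
  If the paths touch, then one of the $49$ pairs of such vertices has distance at most $2\rho+1 < R$.
  By the minimality of $R$ and the constant row sums, each pair does so with probability less than $\varepsilon$.
 \end{proof}

 Choose independent uniform vertices of $Y$: a vertex $u_a$ for each $a \in V(F) \cup E(F)$, and a vertex $w_\iota$ for each incidence $\iota = \{v,e\}$.
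 For $a \in \iota$, choose a uniform shortest path $P_{a,\iota}$ from $u_a$ to $w_\iota$.
 Let $Z_a$ be the union of the paths $P_{a,\iota}$.
 For each of these paths, also draw two \emph{spare} random paths conditioned on its type.
 There are $q$ paths in total.

 We want all paths to have length at most $2R$.
 We also want $P_{a,\iota}$ and $P_{a',\iota'}$ not to touch if $a \neq a'$ and $\iota \neq \iota'$, in which case they are independent.
 Finally, no spare path should touch any other path.
 By Claims~\ref{cl:close} and~\ref{cl:touch}, this fails with probability at most $q\varepsilon + 49q^2\varepsilon < 1$.
 When it holds, the sets $Z_a$ form a model.
 From each pair of spare paths, take the even positions of one and the odd positions of the other.
 As shortest paths are induced, these vertices form a reserve.
\end{proof}

The reserve serves to undo the flip.
Spare vertices are used in a similar way in \cite{BKO24}.

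\begin{lemma}\label{la:unflip}
 If a model in $G^*$ with union $W$ has a reserve, then $G^*[W]$ is a vertex-minor of $G$.
\end{lemma}

\begin{proof}
 Keep only $W$ and one reserve vertex $d_c$ for each color $c$ occurring in $W$.
 Over $\FF_2$, the adjacency of distinct vertices of colors $c,c'$ is their adjacency in $G^*$ plus $\beta_{cc'}$, for a symmetric matrix $\beta$ with columns $\beta_c$.
 The vertices $d_c$ are isolated in this part of $G^*$.

 If $\beta_{cc} = 1$, complement at $d_c$ and delete it.
 This preserves the description and adds $\beta_c\beta_c^\tr$ to $\beta$.
 If the diagonal is zero and $\beta_{cc'} = 1$, pivot away $d_cd_{c'}$.
 This adds $\beta_c\beta_{c'}^\tr + \beta_{c'}\beta_c^\tr$.
 In both cases the columns of the colors used become zero, and zero columns stay zero.
 So we reach $\beta = 0$.
\end{proof}

The passage from induced minors to vertex-minors is known (see \cite{Davies22}).
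We include a proof of the form we need.

\begin{lemma}\label{la:extract}
 A graph with a model of $F$ has $F$ as an induced minor.
 Moreover, from any graph $H$ one can compute $F$ such that every graph with a model of $F$ has $H$ as a vertex-minor.
\end{lemma}

\begin{proof}
 For each edge $e = vw$, take a shortest path in $Z_e$ from a vertex touching $Z_v$ to a vertex touching $Z_w$.
 It avoids $Z_v \cup Z_w$.
 Call its last vertex the \emph{link} of $e$, and add its other vertices to $Z_v$.
 Delete everything except the links and the sets $Z_v$ for $v \in V(F)$.
 These sets are connected and do not touch each other.
 The links are independent, and each touches just the sets of its two ends.
 This gives the induced minor.

 For the second statement, let $V(H) = \{1,\dots,h\}$ with $h \geq 2$.
 Form a subcubic graph $H_1$ by replacing each vertex $v$ by a path $v_1v_1'v_2v_2'\dots v_h$, and each edge $uv$ by the edge $u_vv_u$.
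 Pivoting away $v_i'v_{i+1}$ for $i = h-1,\dots,1$ contracts each path, so $H$ is a vertex-minor of $H_1$.
 In turn, $H_1$ is a vertex-minor of each of its subdivisions, by complementing at the subdividing vertices and deleting them.
 Let $F$ arise from $H_1$ by replacing every edge by a path with six edges.

 We remove the vertices of each $Z_v$ one by one, keeping the graph on $Z_v$ and its at most three links connected.
 If a vertex is not a cut vertex of this graph, we delete it.
 Otherwise we first complement at it, which joins any two of its neighbors that lie in different components.
 No other part of the graph changes.
 What remains is the line graph of $F$, except that each triangle may have lost one edge.
 In each remaining triangle, complement at one corner and delete it.
 The outside neighbor of that corner becomes a branch vertex, and we obtain a subdivision of $H_1$.
\end{proof}

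\begin{proof}[Proof of Lemma~\ref{la:dichotomy}]
 Part (a) follows from Lemmas~\ref{la:model}, \ref{la:unflip} and~\ref{la:extract}, with $\delta$ small enough for all $h$-vertex graphs $H$.
 For (b), suppose first that $G^* \neq G$.
 Then $G$ has density above $1/2$ within or between classes of size at least $1/\delta$.
 For small enough $\delta$ it contains $K_{h,h}$ by the K\H{o}v\'ari-S\'os-Tur\'an theorem.
 If $G^* = G$, apply Lemmas~\ref{la:model} and~\ref{la:extract} to each $h$-vertex graph with a dominating vertex added.
\end{proof}

\section{An FPT Isomorphism Test for Graphs Excluding a Vertex-Minor}\label{sec:algorithm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sparse}]
 Both classes are closed under induced subgraphs.
 Take $\delta$ from Lemma~\ref{la:dichotomy}, and $t$ and $s$ as in Section~\ref{sec:overview}.

 We solve a more general problem recursively.
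 The input is a group $\Gamma \in \CG_s$ acting on a set $C$ of colors, and a list of graphs from the class whose vertices are colored by $C$.
 The group acts on isomorphism types of colored graphs by renaming the colors.
 The task is to solve the family of types of the given graphs.
 Isomorphism testing is the case of two graphs, one color and the trivial group.
 Whenever a normalization splits the list, we continue with each part separately.

 \emph{Step 1: refining.}
 Run the Weisfeiler-Leman algorithm on all graphs.
 The group acts on the set $D$ of initial pair colors.
 In each round, the new colors are strings on $D \cup D^2$.
 Normalize the sets of new colors that occur in the graphs, using Theorem~\ref{thm:multisets}(a).
 Then all graphs use one invariant set of at most $n^2$ colors, which becomes the next $D$.
 Finally, recolor the vertices by the diagonal colors.
 The new colors are computed equivariantly and determine the old ones, so the answer does not change.
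 All graphs are now stable and use the same set $C$ of at most $n$ colors.

 For each graph, record which pairs of colors are flipped and which triples are $\delta$-irregular.
 Also record the isomorphism types of the point structures of these triples, using Lemma~\ref{la:points}.
 The records are derived strings, and we normalize them.

 \emph{Step 2: splitting.}
 Suppose there are irregular triples.
 Choose a standard copy of each type of point structure.
 In each graph, identify the structure of each irregular triple $\tau$ with its standard copy $X_\tau$ in an arbitrary way.
 Let
 \[\widehat\Gamma \coloneqq \Big(\prod_\tau \Aut(X_\tau)\Big) \rtimes \Gamma \in \CG_s\]
 act on the disjoint union of $C$ and the sets $X_\tau$.
 Recolor each vertex by its old color together with its point in $X_\tau$, for all irregular $\tau$ whose first entry is its class.
 An isomorphism that renames the old colors by $\gamma$ induces isomorphisms of the point structures.
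 So it renames the new colors by an element of $\widehat\Gamma$ above $\gamma$.
 Hence the answer for $\Gamma$ is the image of the answer for $\widehat\Gamma$.
 The new colors are strings, and we normalize the sets of those that occur.
 We then recurse with the group induced on these at most $n$ colors.
 Every graph has gained at least one color class.

 \emph{Step 3: decomposing.}
 Otherwise all graphs are $\delta$-uniform.
 Graphs with a single vertex are handled by computing orbits on $C$.
 For all others, $G^*$ is disconnected by Lemma~\ref{la:dichotomy}.
 Recursively solve the list of all colored graphs $G[Z]$, where $G$ is in our list and $Z$ is a component of $G^*$.
 Adjacency between different components is given by the table of flipped pairs, which is common to all graphs and $\Gamma$-invariant.
 So $\gamma$ maps the type of $G$ to the type of $G'$ exactly if it maps the multiset of types of the graphs $G[Z]$ to the corresponding multiset for $G'$.
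 Theorem~\ref{thm:multisets}(b) now gives the answer.

 For the running time, note that every graph passed to a recursive call has fewer vertices than its parent, or the same vertices and more colors.
 So the depth is at most $n^2$.
 The graphs in all calls of one depth have at most $2n$ vertices in total, and every call receives at most $n$ colors.
 Apart from recursion, each call takes time $f(h)n^{\CO(1)}$, and all bounds are computable from $h$.

 Finally, a $K_h$-minor-free graph has neither $K_{h,h}$ as a subgraph nor $K_h$ as an induced minor.
\end{proof}

\begin{remark}
 The algorithm does not need to know the excluded graph, and it uses the hypothesis only in Step~3.
 On arbitrary inputs it therefore either decides isomorphism, or correctly reports that an input graph satisfies both conclusions of Lemma~\ref{la:dichotomy}.
\end{remark}

Rank-width does not increase under taking vertex-minors \cite{Oum05}, and the $(k+2) \times (k+2)$ grid has rank-width $k+1$ \cite{Jelinek10}.
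This gives one more consequence.

\begin{corollary}
 Isomorphism of graphs of rank-width at most $k$ can be decided in time $f(k)n^{\CO(1)}$ for a computable function $f$.
\end{corollary}

\section{Conclusion}

One algorithm, with one exponent, decides isomorphism on all proper minor-closed and all proper vertex-minor-closed classes.
It refines colors, splits classes along small eigenspaces, and decomposes the flipped graph into components.

We have made no attempt to optimize $f$.
For $K_{3,h}$-minor-free graphs our bound is far worse than the one in \cite{Neuen21}.
Can time $2^{h^{\CO(1)}}n^{\CO(1)}$ be achieved for an excluded vertex-minor?
It would also be interesting to know whether groups can be avoided altogether.
Does every proper vertex-minor-closed class have bounded Weisfeiler-Leman dimension?

\begin{thebibliography}{99}
\bibitem{YCL26} Ye, Chu, Lin. An isomorphism test for maximum degree $d$ running in time $d^{O(\log d)}n^{O(1)}$; Theorem~1 of reference [39] in \cite{HJ26b}, as quoted in Appendix~Z of that paper.
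\end{thebibliography}

\end{document}
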